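\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diam}{diam}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}

\title{Formation of stripes up to the Ising critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-dimensional nearest neighbor Ising ferromagnet perturbed by a weak long-range antiferromagnetic interaction $\gamma^3V(\gamma x)$. The potential $V$ can be the screened Coulomb potential, or it can have a tail $|x|^{-p}$ with $p>3$. Models of this kind have striped ground states, and they have been conjectured to have Gibbs states with horizontal and with vertical stripes at positive temperature. We prove that, if the ferromagnetic coupling is at most the threshold $J_c$ for stripe formation, this happens at \emph{every} temperature below the critical temperature of the unperturbed ferromagnet, once $\gamma$ is small enough. The rotation symmetry of the lattice is thus spontaneously broken, in a regime where the domain walls are rough and the system is far from its ground states. We also compute the stripe width and the free energy to leading order in $\gamma$. The proof is a Peierls argument that uses neither reflection positivity nor a cluster expansion: the two orientations are compared, in domains of arbitrary shape, by an entropy inequality.
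\end{abstract}

\section{Introduction and main results}

The subject of this paper is the Ising model on $\Z^2$ with formal Hamiltonian
\be H_\gamma=-J\sum_{\langle x,y\rangle}\sigma_x\sigma_y+\sum_{\{x,y\}}\gamma^3V\big(\gamma(x-y)\big)\sigma_x\sigma_y\,,\label{H}\ee
with sums over nearest neighbor pairs and over all pairs of distinct sites, respectively. Here $J>0$, $\gamma$ is small, and $V$ is a positive superposition of Yukawa potentials:
\be \hat V(k)=\int_0^\infty\frac{\varpi(da)}{k^2+a^2}\,,\qquad 0<\int_0^\infty(a^{-2}+a^{-3})\,\varpi(da)<\infty\,.\label{V}\ee
Thus $V$ is positive and radially decreasing, and $\int(1+|x|)V<\infty$. One example is the screened Coulomb potential $e^{-|x|}/|x|$. The choice $\varpi(da)=a^{p-1}1_{a<1}da$ gives a soft-core potential with tail proportional to $|x|^{-p}$, for any $p>3$. The factor $\gamma^3$ makes repulsion and surface tension compete on the scale $\gamma^{-1}$. As $\gamma\to0$, the energy of a straight domain wall changes sign at
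\be J_c=\int_{y_1>0}y_1V(y)\,dy=\frac12\int a^{-3}\varpi(da)\,.\ee

Much is known about the ground states of such models. For the interaction $|x|^{-p}$ with $p>2d$, Giuliani, Lieb and Seiringer \cite{GLS} proved that periodic stripes are asymptotically optimal as $J\to J_c^-$, and that a typical window of a ground state is striped. Exact optimality was proved in \cite{GS}; see \cite{GR,DR,K} for continuum models and smaller exponents. Recently Reggiani \cite{R} proved that stripes minimize the isotropic perimeter plus a Coulomb or Yukawa energy whenever the optimal width is finite.

Less is known at positive temperature. Ferromagnetic order is absent for $d<p\le d+1$ \cite{BCK}. Giuliani, Lebowitz and Lieb \cite{GLL06} formulated the expectation that there are striped Gibbs states with two possible orientations, and pointed out that the available methods do not apply. The problem is raised again in \cite{GLL08}, together with the related question of the mesoscopic ``foam'' that a repulsive Kac potential creates out of two coexisting phases \cite{LP}. For the physical theory of stripe melting see \cite{AKPS}.

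There are three obstacles. At fixed temperature the walls of wide stripes are rough, so one cannot expand around a ground state. The Hamiltonian is not reflection positive. Finally, the symmetry to be broken is a rotation, which does not preserve the interior of a contour. In other models with orientational order the last obstacle was overcome precisely by reflection positivity \cite{HL} or by a cluster expansion \cite{DG}.

To state the result, let $\beta_c$ be the critical inverse temperature of the nearest neighbor model $H_0$. For $\beta>\beta_c$ put $K=\beta J$, and define $K^*<K$ by $\sinh2K\sinh2K^*=1$. The spontaneous magnetization of $H_0$ is $m=(1-\sinh^{-4}2K)^{1/8}$, and its surface tension along an axis is $\tau_\beta=2(K-K^*)$. To stripes of width $h/\gamma$ and magnetization $\pm m$ we associate the free energy
\be e_{\rm s}(h)=\frac{\tau_\beta}h+\frac{\beta m^2}2\int\Big(1-\frac{\tanh(ah/2)}{ah/2}\Big)\frac{\varpi(da)}{a^2}\,.\label{es}\ee
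This function has a unique minimizer $h^*<\infty$ if
\be \tau_\beta<2\beta m^2J_c\,,\label{cond}\ee
see Appendix \ref{A}. If $J\le J_c$, then (\ref{cond}) holds for \emph{all} $\beta>\beta_c$, because
\[ m^2\ge m^8=1-\Big(\frac{\sinh2K^*}{\sinh2K}\Big)^2>1-\frac{K^*}K=\frac{\tau_\beta}{2\beta J}\,.\]
For any $J$, it holds when $\beta>\beta_c$ is close enough to $\beta_c$.

We regard $\sigma^\gamma(x)=\sigma_{\lfloor x/\gamma\rfloor}$ as an element of the unit ball of $L^\infty(\R^2)$, with the weak-$*$ topology. For $i=1,2$, let $\Pi_i$ be the law of $m\sign\sin\pi(x_i/h^*-\theta)$, with $\theta$ uniform in $[0,2)$. Let $f_\gamma(\beta)$ be the free energy per site of $H_\gamma$ in the thermodynamic limit.

\begin{theorem}
Let $\beta>\beta_c$ satisfy {\rm(\ref{cond})}.
\begin{itemize}
\item[\rm(i)] There are translation invariant Gibbs states $\mu^1_\gamma,\mu^2_\gamma$ of $H_\gamma$ at inverse temperature $\beta$, related by a rotation of $90^\circ$, under which the law of $\sigma^\gamma$ converges to $\Pi_1$ and to $\Pi_2$, respectively, as $\gamma\to0$. In particular, the rotation symmetry is broken for all $0<\gamma<\gamma_0(\beta,J,V)$.
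\item[\rm(ii)] For arbitrary translation invariant Gibbs states, every limit point of the law of $\sigma^\gamma$ is a convex combination of $\Pi_1$ and $\Pi_2$.
\item[\rm(iii)] $\displaystyle\lim_{\gamma\to0}\gamma^{-1}\beta\big(f_\gamma(\beta)-f_0(\beta)\big)=e_{\rm s}(h^*)$.
\end{itemize}
\end{theorem}

Parts (ii) and (iii) are positive temperature counterparts of the results of \cite{GLS}. They would be compatible with a liquid of large horizontal and vertical domains. The main statement is (i), which excludes such a liquid: at fixed $\gamma>0$, one orientation prevails in the whole infinite system.

The condition $\beta>\beta_c$ is sharp. For $\beta\le\beta_c$ all Gibbs states of $H_\gamma$ converge locally to the unique Gibbs state of $H_0$, so that $\sigma^\gamma\to0$ in probability. We make no claim about positional order of the stripes at fixed $\gamma$. The proof needs $\int|x|V<\infty$ and a differentiable surface tension, and so it does not cover dipolar or unscreened Coulomb tails, or three dimensions.

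Here is an outline. In Section \ref{S2} we collect three properties of a continuum energy. In particular, a wall between the two orientations costs a positive energy per unit length, while a phase mismatch between stripes of the same orientation can be repaired at an arbitrarily small cost per unit length. In Section \ref{S3} we define partition functions that can be cut and glued with correspondingly small errors. In Section \ref{S4} we show that order in a square of side $L$ forces the two orientations to have almost the same free energy in \emph{every} subdomain of the square. In Section \ref{S5} this gives a Peierls bound in a larger square, and we conclude by induction on $L$.

Several tools are borrowed. The decomposition of the potential in Appendix \ref{A}, and the rigidity of its equality cases for the isotropic perimeter, are due to Reggiani \cite{R}. The phase labels and minimal sections come from the $L^1$ theory of the Wulff crystal \cite{BIV,CP}. The contours are of the kind used in \cite{LMP}. Section \ref{S4} adapts the proof of Shearer's inequality \cite{CGFS}, which enters a Peierls argument in a different way in \cite{PS}.

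\section{Profiles and their energies}\label{S2}

The surface tension of $H_0$ is a norm $\tau$ on $\R^2$. The two-point function at the dual coupling $K^*$ is bounded by $e^{-\tau(x)}$ and equals $e^{-\tau(x)+o(|x|)}$. By the exact solution, $\tau$ is the support function of
\be \{k:\ \cosh k_1+\cosh k_2\le1+\cosh\tau_\beta\}\,,\label{wulff}\ee
see \cite{MW,ABSZ,PV}. This set is strictly convex, so $\tau$ is differentiable away from $0$. Expanding in power series, one sees that $\tau_\beta\mathbf n$ is an interior point of (\ref{wulff}) for every unit vector $\mathbf n$ off the axes. Hence $\tau(\mathbf n)\ge\tau_\beta$, with equality only along the axes.

\medskip
\noindent\emph{Units and parameters.} Let $n=\lfloor(h^*/\gamma)^{1/5}\rfloor$ and $N=\sqrt2\,n^5$, so that $\gamma N\to r_0:=\sqrt2\,h^*$. From now on we shrink the lattice by $N$ and \emph{rotate it by $45^\circ$}, and we rotate $\tau$ with it. The lattice becomes $\{(i,j)/2n^5:\ i+j\text{ even}\}$. The limiting potential is $v(x)=\beta m^2r_0^3V(r_0x)$, and the \emph{optimal patterns} are
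\be s^\pm_\theta(x)=\sign\sin\pi(x_1\pm x_2-\theta)\,,\qquad\theta\in[0,2)\,.\ee
The sign $\pm$ denotes the orientation. Their energy density is $e_*=r_0e_{\rm s}(h^*)$.

We choose, in this order: a small $\delta$; a large integer $\rho$, with $\ell=\rho^5$ and $w=\rho^{10}$; a small $\eps$; a large multiple $W$ of $4w$; and finally a large $n$. Constants $C,c>0$ depend only on $\beta,J,V$. The symbol $o(1)$ refers to $n\to\infty$ with the other parameters fixed. The symbol $\kappa$ denotes quantities that are as small as we wish if $\rho$ is large, then $\eps$ is small, and then $n$ is large. In particular we may assume $\kappa\le\delta$. Both symbols are uniform in all domains and configurations.

The closed squares of the grids of mesh $g=n^{-2}$, $1$, $w$ and $W$ are called \emph{boxes}, \emph{cells}, \emph{blocks} and \emph{tiles}, respectively. If $q$ is a square, $kq$ is the concentric square $k$ times as large. Distances between sets are taken in the maximum norm. A \emph{region} is a finite union of blocks. Its boundary consists of \emph{sides} of length $w$.

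\medskip
\noindent\emph{Seams.} A \emph{profile} is a $\pm1$-valued function $u$ of locally bounded variation. We write $\Per(u;A)$ for the integral of $\tau(\mathbf n)$ over the walls of $u$ in the interior of $A$, where $\mathbf n$ is the normal. If $A$ and $A'$ are unions of cells with disjoint interiors, $A$ is bounded, and $|f|\le1/m$, we put
\begin{align}
K_A(f)&=\frac12\iint_{A\times A}v(x-y)f(x)f(y)-e_*|A|+b|\partial A|\,,\label{K}\\
D_{A,A'}(f)&=\iint_{A\times A'}v(x-y)f(x)f(y)-2b|\partial A\cap\partial A'|\,.
\end{align}
For bounded sets, $K_{A\cup A'}=K_A+K_{A'}+D_{A,A'}$. The constant $b$ is
\[ b=\frac14\int|y_1|\,v(y)\,C_s(y)\,dy\,,\]
where $C_s(y)$ is the spatial mean of $s(x)s(x+y)$ for an optimal pattern $s$. It does not depend on $s$, and $y_1$ may be replaced by $y_2$. This is the reason for the rotation: all cuts cross the stripes at $45^\circ$, so their energy depends neither on the phase nor on the orientation.

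Consider the unit edges of $\partial A$ within distance $\rho$ of $A'$. Such an edge is \emph{smooth} if, in its $\rho$-neighborhood, $A$ and $A'$ coincide with complementary half-planes and $f$ is within $1/\rho$ in $L^1$ of an optimal pattern. Otherwise it is \emph{rough}. In Appendix \ref{B} we show that
\be |D_{A,A'}(f)|\le\kappa|\partial A|+C\,\#\{\text{rough edges}\}\,.\label{seam}\ee

A spin configuration $\sigma$ is identified with the function $f=\sigma/m$, constant on the Voronoi cells of the lattice and zero where $\sigma$ is not defined. For spin configurations, $K_A(\sigma)$ and $D_{A,A'}(\sigma)$ are defined with the exact kernel $\beta m^2(\gamma N)^3V(\gamma N(\bar x-\bar y))1_{\bar x\ne\bar y}$, where $\bar x$ is the site closest to $x$. Then $N$ times the first term in (\ref{K}) is the antiferromagnetic part of $\beta H_\gamma$. Let $\bar f$ be the average of $f$ on each box. Appendix \ref{B} also shows that
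\be K_A(\sigma)=K_A(\bar f)+o(1)|A|\,,\qquad D_{A,A'}(\sigma)=D_{A,A'}(\bar f)+o(1)|\partial A|\,.\label{disc}\ee

\medskip
\noindent\emph{Fillings.} Fix a region $G$, an orientation $\pm$, and phases $\theta_S$ for some of the sides $S$ of $G$. Let $S'$ be the middle part of $S$, of length $w-2\ell$. Let $R_S\subset G$ be the rectangle with base $S'$ and height $\ell$. These rectangles have disjoint interiors. The \emph{filling} of $G$ is the profile
\[ u(x)=\sign\sin\pi\Big(x_1\pm x_2-\theta_S\big(1-\operatorname{dist}(x,S')/\ell\big)\Big)\quad\text{in }R_S\,,\]
and $u=s_0^\pm$ in the rest of $G$. In Appendix \ref{B} we prove that, whatever the phases are,
\be \Per(u;G)+K_G(u)\le\kappa|\partial G|\,.\label{fill}\ee

\medskip
\noindent\emph{Stability.} If a profile $u$ on $\R^2$ coincides with $s=s_0^+$ outside a bounded set, its excess energy is
\[ \cE(u)=\Per(u;A)-\Per(s;A)+\frac12\iint v(x-y)\big[u(x)u(y)-s(x)s(y)\big]\,,\]
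where $A$ is any sufficiently large square. Let $\mathcal N_{R,\eta}(u)$ be the number of $x\in\Z^2$ such that $u$ is not within $\eta$ of an optimal pattern in $L^1(x+[-R,R]^2)$. In Appendix \ref{A} we show that for all $R,\eta>0$ there is $c(R,\eta)>0$ such that
\be \cE(u)\ge c(R,\eta)\,\mathcal N_{R,\eta}(u)\,.\label{stab}\ee

\section{Clusters and localized free energies}\label{S3}

Let $z$ be the following family of two-valued random variables, each attached to a point of the plane, and let $\PP$ be its law. The dual sites carry the Ising model with coupling $K^*$. The midpoints of the edges carry independent Bernoulli variables of parameter $1-e^{-2K^*}$. The sites carry independent fair signs, called \emph{marks}. An edge is closed, and its dual edge is dual-open, if the two adjacent dual spins agree and the Bernoulli variable equals $1$. Otherwise it is open.

The edge configuration $\omega$ is distributed according to the Fortuin--Kasteleyn measure of $H_0$, whose standard properties we use freely \cite{Gr}. It satisfies the FKG inequality and has finite energy, also after conditioning on the states of finitely many edges. The infinite cluster has density $m$. The probability of a dual connection is the dual two-point function. If we give each finite cluster the mark of its lexicographically first site, and the infinite cluster the sign $+$, we obtain the plus state $\mu^+$ of $H_0$.

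For disjoint finite sets $X,Y,Y'$ of points,
\be \Big|\log\frac{\PP(z_X\,|\,z_Y,z_{Y'})}{\PP(z_X\,|\,z_{Y'})}\Big|\le C\sum_{x\in X,\,y\in Y}e^{-cN|x-y|}\,.\label{mix}\ee
Indeed, by \cite[Corollary 1.3]{DSS}, the covariance of two spins of a ferromagnet in arbitrary, possibly infinite, external fields is at most their zero-field correlation. Under any conditioning of other dual spins, the four probabilities $p_{\pm\pm}$ of the dual spins at $x,y$ are bounded below. Hence $|\log(p_{++}p_{--}/p_{+-}p_{-+})|\le Ce^{-cN|x-y|}$. Changing $z_X$ and $z_Y$ one variable at a time gives (\ref{mix}).

For a region $\La$, let $\La^\circ$ be the graph of the sites at distance more than $2g$ from $\La^c$. A cluster of $\omega$ in $\La^\circ$ is a \emph{boundary cluster} if one of its sites has a lattice neighbor outside $\La^\circ$. Given $z$, a spin configuration on $\La^\circ$ is \emph{admissible} if it is constant on clusters, and each cluster other than the boundary clusters carries the mark of its first site. The restriction of an admissible configuration to a smaller region is admissible.

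An \emph{arm} of a box $q$ is an open path from $q$ to the boundary of $2q$. The box is \emph{sound} if an open circuit in $2q$ surrounds it. In this case all its arms belong to one cluster. Given an admissible $\sigma$, the \emph{label} of $q\subset\La$ is $\pm1$ if the following hold: $q$ is sound and at distance at least $4g$ from $\La^c$; all its arms carry the spin $\pm1$; and the average of $\sigma$ on $q$ is within $1/\log n$ of $\pm m$. Otherwise the label is $0$.

The labels form a function $\lambda$ on $\La$, and $|\bar f-u|\le C|\lambda-u|+o(1)$ for every profile $u$. There are only $3^{n^4|\La|}=e^{o(1)N|\La|}$ such functions.

A block $B$ is \emph{$\pm$good} if $\|\lambda-s^\pm_\theta\|_{L^1(B)}\le\eps$ for some $\theta$. A side of $\La$ is $\pm$good if the block of $\La$ containing it is. We define
\begin{align}
H^\pm_\La(\sigma)&=K_\La(\sigma)+Mw\,\#\{\text{sides of $\La$ that are not $\pm$good}\}\,,\\
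F_\pm(\La)&=-\frac1N\log\EE\Big[\max_{\sigma\text{ admissible}}e^{-NH^\pm_\La(\sigma)}\Big]\,.\label{F}
\end{align}
The constant $M$ depends only on $\beta,J,V$ and is fixed in Appendices \ref{C} and \ref{D}. The maximum in (\ref{F}) depends only on the variables in $X(\La)$, the set of points at distance at least $g$ from $\La^c$. Translations by $w\Z^2$ preserve $F_\pm$, and the rotation by $90^\circ$ exchanges $F_+$ and $F_-$.

We need three estimates. First, if $\La$ and $\La'$ do not touch, then (\ref{seam}), (\ref{disc}) and (\ref{mix}) give
\be |F_+(\La\cup\La')-F_+(\La)-F_+(\La')|\le\kappa|\partial\La|\,.\label{union}\ee

Second, let $\La\subset\La'$ be regions, with $\La$ possibly empty. Let $G$ be the union of the remaining blocks of $\La'$. Let $j$ be the number of blocks of $\La'$ that touch both $\partial\La'$ and $\partial\La\cap\partial G$. In Appendix \ref{D} we prove the gluing estimate
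\be F_+(\La')\le F_+(\La)+\kappa|\partial G|+Cwj+o(1)|G|\,.\label{glue}\ee
Note that no error is proportional to the size of $\La$.

Third, let $U$ be a region. Let $U_-$ be a possibly empty region outside $U$ that touches no other block outside $U$. Define $H_U$ like $H_U^+$, except that on the sides shared with $U_-$ we replace $+$good by $-$good. Let $Z_U(\lambda)$ be the expectation of $\max e^{-NH_U(\sigma)}$, where the maximum is over the admissible $\sigma$ with labels $\lambda$, and is zero if there are none. In Appendix \ref{C} we show that for each $\lambda$ there is a profile $u$ on $\R^2$, equal to $s_0^+$ on all blocks that do not touch $U\cup U_-$, such that
\be -\frac1N\log Z_U(\lambda)\ge\cE(u)+\|u-\lambda\|_{L^1(U)}-\kappa\big(|\partial U|+\diam U\big)-o(1)|U|\,.\label{upper}\ee

Let $\La_L=[0,L]^2$, with $L$ a multiple of $W$. Using (\ref{glue}) with $\La=\emptyset$, and summing (\ref{upper}) over $\lambda$, we obtain
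\be |F_+(\La_L)|\le\kappa L+o(1)L^2\,.\label{apriori}\ee

\section{Comparison of the two orientations}\label{S4}

For each $z$ fix a maximizer $\sigma^*$ in the definition of $F_+(\La_L)$. Let $\nu_L$ be the probability measure on the variables in $X(\La_L)$ whose density with respect to $\PP$ is proportional to $e^{-NH^+_{\La_L}(\sigma^*)}$. Extend the labels of $\sigma^*$ by $s_0^+$ outside $\La_L$. We call a block $B$ \emph{$\pm$perfect} if $\|\lambda-s^\pm_\theta\|_{L^1(3B)}\le\eps/2$ for some $\theta$. We say that $\La_L$ is \emph{ordered} if the $\nu_L$-expected fraction of its blocks that are not $+$perfect is at most $2\delta$.

In this section we prove that, \emph{if $\La_L$ is ordered}, then every region $\La\subset\La_L$ at distance at least $3w$ from $\partial\La_L$ satisfies
\be |F_+(\La)-F_-(\La)|\le C\delta\big(|\partial\La|+L\big)\,.\label{compare}\ee

We first distribute $F_+(\La_L)$ over the blocks. If $\mathcal H$ denotes relative entropy, then
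\[ F_+(\La_L)=\nu_L\big(H^+_{\La_L}(\sigma^*)\big)+N^{-1}\mathcal H(\nu_L|\PP)\,.\]
Let $k_B$ be the share of $H^+_{\La_L}(\sigma^*)$ belonging to the block $B$. It consists of half the double integral over $B\times\La_L$, the term $-e_*|B|$, and the boundary terms and penalties of the sides of $\La_L$ in $B$.

Let $A\subset\La_L$ be a region, and let $A'$ be the union of the other blocks of $\La_L$. Apart from the penalties, $\sum_{B\subset A}k_B=K_A+\frac12D_{A,A'}$. Restricting $\sigma^*$ to $A$ changes $f$ and $\lambda$ in $A$ only within distance $5g$ of the \emph{cut} $\partial A\cap\partial A'$. Hence a $\pm$perfect block is $\pm$good after the restriction. Moreover, on a side of the cut that belongs to a perfect block, all but $C\rho$ edges are smooth. By (\ref{seam}) and (\ref{disc}),
\be H^+_A(\sigma^*|_A)\le\sum_{B\subset A}k_B+\kappa|\partial A|+Cw\,n_A\,,\label{cut}\ee
where $n_A$ is the number of blocks of $A$ that touch the cut and are not $+$perfect.

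Next we treat the entropy. Call a point \emph{central} if its distance from all block boundaries is at least $g$. Order $X(\La_L)$ so that the central points come first. By the chain rule, $\mathcal H(\nu_L|\PP)=\sum_x\eta_x$, where $\eta_x\ge0$ is the conditional relative entropy of $z_x$ given its predecessors.

Apply the chain rule also to the marginal of $\nu_L$ on $X(A)$. Forgetting the predecessors outside $X(A)$ increases the conditional entropy under $\nu_L$. Its effect on the conditional probabilities under $\PP$ is bounded by (\ref{mix}). Thus
\be \mathcal H\big(\nu_L|_{X(A)}\big|\PP\big)\le\sum_{x\in X(A)}\eta_x+C\sum_{x\in X(A)}\ \sum_{y\notin X(A),\ y\text{ before }x}e^{-cN|x-y|}\,.\label{entropy}\ee
If $y$ is central, then $|x-y|\ge2g$, and these pairs contribute $o(1)|\partial A|$. If $y$ is not central, neither is $x$. Such pairs are close only near the block corners on $\partial A$, and they contribute at most $CgN$ per corner. So the last term in (\ref{entropy}) is $o(1)N|\partial A|$.

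Assign each point to a block containing it, and put $\varphi_B=\nu_L(k_B)+N^{-1}\sum_{x\in B}\eta_x$. Then $\sum_B\varphi_B=F_+(\La_L)$. Using the marginal of $\nu_L$ as a trial state in the Gibbs variational principle for $F_+(A)$, we get
\be F_+(A)\le\sum_{B\subset A}\varphi_B+\kappa|\partial A|+Cw\,\nu_L(n_A)\,.\label{trial}\ee

Now let $\La\subset\La_L$ be any region, and sum (\ref{trial}) over the sets $A_t=(\La+t)\cap\La_L$, $t\in w\Z^2$. Each block of $\La_L$ is covered exactly $|\La|/w^2$ times. At most $C|\partial\La|/w$ blocks of $\La$ touch $\partial\La$. Since $\La_L$ is ordered,
\[ \sum_t\nu_L(n_{A_t})\le C\,\frac{|\partial\La|}w\,\delta\,\frac{L^2}{w^2}\,.\]

Group the vectors $t$ into the $(L+w)^2/w^2$ classes modulo $L+w$. Within one class, the sets $A_t-t$ do not touch each other. They cover $\La$ except for its intersection with at most one row and one column of blocks. By (\ref{union}) and (\ref{glue}),
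\[ F_+(\La)\le\sum_{t\in\text{class}}F_+(A_t)+\kappa\big(|\partial\La|+L\big)+Cwj\,.\]
The average of $j$ over the classes is at most $C|\partial\La|/L$, and $w/L\le w/W\le\delta$. Averaging over the classes therefore yields
\be F_+(\La)\le\psi|\La|+C\delta\big(|\partial\La|+L\big)\,,\qquad\psi:=\frac{F_+(\La_L)}{(L+w)^2}\,.\label{oneside}\ee

The opposite bound follows by applying (\ref{oneside}) to the complement. Let $\La$ be at distance at least $3w$ from $\partial\La_L$, and let $\hat\La$ consist of the blocks of $\La_L$ that do not touch $\La$. By (\ref{union}), (\ref{glue}) with $j=0$, and (\ref{oneside}),
\[ \psi(L+w)^2=F_+(\La_L)\le F_+(\La)+\psi|\hat\La|+C\delta\big(|\partial\La|+L\big)\,.\]
We have $0\le(L+w)^2-|\hat\La|-|\La|\le Cw(|\partial\La|+L)$, and $w|\psi|\le\kappa$ by (\ref{apriori}). Hence
\[ \big|F_+(\La)-\psi|\La|\big|\le C\delta\big(|\partial\La|+L\big)\,.\]
The same bound holds for the rotated region, that is, for $F_-(\La)$. This proves (\ref{compare}).

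\section{Contours and long-range order}\label{S5}

We now show by induction that every $\La_L$ is ordered. Fix $L$, and assume that all the smaller squares are ordered. For $L=W$ this assumption is empty.

A tile has \emph{type} $\pm$ if all its blocks, except for a fraction at most $\delta$, are $\pm$perfect. The tiles outside $\La_L$ have type $+$. A tile $T$ is \emph{correct} if the nine tiles of $3T$ have a common type. A \emph{contour} $\Gamma$ is a connected component of the union of the incorrect tiles.

Each component $O$ of $\R^2\setminus\Gamma$ has a connected boundary. The tiles of $O$ touching $\Gamma$ are correct, so they have a common type, which we call the type of $O$. The next layer of tiles of $O$ has this type as well. Every tile that is not of type $+$ belongs to, or is surrounded by, a contour whose unbounded component has type $+$.

Fix such a contour $\Gamma$, consisting of $k$ tiles. For $t\in w\Z\cap[W/4,W/2]$, let $U$ be the set of points of $\La_L$ within distance $W+t$ of $\Gamma$. The other blocks of $\La_L$ form two regions $\La_+$ and $\La_-$, according to the type of the component containing them. We have $|U|\le CW^2k$ and $|\partial U|+\diam U\le CWk$.

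A given block touches the cut between $U$ and $\La_+\cup\La_-$ for at most two values of $t$. So we can choose $t$ such that at most $C\delta kW/w$ of the blocks touching the cut fail to be perfect with the sign of their component. Define $H_U$ with $U_-=\La_-$. As in (\ref{cut}),
\be H^+_{\La_L}(\sigma^*)\ge H^+_{\La_+}(\sigma^*|_{\La_+})+H^-_{\La_-}(\sigma^*|_{\La_-})+H_U(\sigma^*|_U)-C\delta Wk\,.\ee
Fix $\Gamma$, the types, $t$, and the labels $\lambda$ of $\sigma^*|_U$. By (\ref{mix}), the $\nu_L$-probability of these data is at most
\be Z_U(\lambda)\exp\Big\{N\big[F_+(\La_L)-F_+(\La_+)-F_-(\La_-)+C\delta Wk\big]\Big\}\,.\label{prob}\ee

If $\La_-$ is not empty, it lies in the bounded components of $\R^2\setminus\Gamma$, which are contained in $\La_L$. It is also at distance more than $W$ from $\Gamma$. Hence it fits, with a margin $3w$, into a translate of $\La_{L'}$, where $L'=\min\{L,kW\}-W$. By the induction hypothesis and (\ref{compare}),
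\[ F_+(\La_-)\le F_-(\La_-)+C\delta Wk\,.\]
By (\ref{union}) and by (\ref{glue}) with $G=U$ and $j\le Ck$,
\[ F_+(\La_L)\le F_+(\La_+)+F_+(\La_-)+C\delta Wk\,.\]
So the square bracket in (\ref{prob}) is at most $C\delta Wk$.

We claim that the profile $u$ in (\ref{upper}) satisfies
\be \cE(u)+\|u-\lambda\|_{L^1(U)}\ge c\sqrt\delta\,Wk\,.\label{cost}\ee
Let $T$ be a tile of $\Gamma$. For each sign, more than $\delta(W/w)^2$ blocks of $3T$ fail to be perfect with that sign. Discard the blocks within distance $2w$ of $\partial\La_L$. There are fewer than $\frac\delta4(W/w)^2$ of them in $3T$, if $W$ is large. Call a remaining block $B$ \emph{faulty} if $\|u-\lambda\|_{L^1(3B)}>\eps/4$, or if $u$ is not within $\eps/4$ of an optimal pattern in $L^1(3B)$.

Suppose that $3T$ contains at least $\frac\delta4(W/w)^2$ faulty blocks. By (\ref{stab}), they contribute at least $c(w,\eps)\delta W^2$ to the left side of (\ref{cost}). This exceeds $W$ if $W$ is large.

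Otherwise, for each sign, $3T$ contains at least $\frac\delta2(W/w)^2$ blocks $B$ such that $u$ is within $\eps/4$ of a pattern of that sign in $L^1(3B)$. Call a cell $Q$ a $\pm$cell if $u$ is within $\eps_0$ of some $s^\pm_\theta$ in $L^1(3Q)$. Here $\eps_0$ is an absolute constant, so small that a $+$cell and a $-$cell can be neither equal nor adjacent. Then $3T$ contains at least $\delta W^2/2$ cells of each kind. By the isoperimetric inequality in a square, it contains at least $c\sqrt\delta\,W$ cells of neither kind. By (\ref{stab}), each of them contributes a constant that does not depend on $\delta,w,\eps,W$. Each point belongs to a bounded number of the squares $3T$, so (\ref{cost}) follows.

Choose $\delta$ so small that the gain $c\sqrt\delta$ dominates the losses $C\delta$. At most $C^k$ contours of $k$ tiles contain or surround a given tile. The other data take $e^{o(1)Nk}$ values. By (\ref{prob}), (\ref{upper}) and (\ref{cost}),
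\be \nu_L(T\text{ is not of type }+)\le\sum_{k\ge1}e^{-c\sqrt\delta\,NWk}\le\delta\ee
for large $n$, uniformly in $L$ and $T$. Hence $\La_L$ is ordered, and the induction is complete.

\medskip
It remains to return to the Gibbs states of (\ref{H}). For a configuration $\sigma$ on $\La_L^\circ$,
\[ \mu^+(\sigma)\le\PP(\sigma\text{ is admissible})\le e^{CNL}\mu^+(\sigma)\,.\]
For the second inequality, close the edges leaving $\La_L^\circ$ and prescribe the marks of the boundary clusters. The penalties, the term $b|\partial\La_L|$, and a change of boundary conditions also contribute factors $e^{O(NL)}$. If $Z_\gamma$ is the partition function of $H_\gamma$ on $\La_L^\circ$ with free boundary conditions, we obtain
\be e^{-NF_+(\La_L)}=e^{Ne_*L^2+O(NL)}\,Z_\gamma/Z_0\,.\ee
Letting $L\to\infty$ and using (\ref{apriori}) gives $\beta(f_\gamma-f_0)=(e_*+o(1))/N$, which is (iii).

By the same bounds, the law of $\sigma^*$ under $\nu_L$ has density at most $e^{CNL}$ with respect to the free boundary Gibbs measure of $H_\gamma$. Tile the plane with independent copies of $\sigma^*$, put plus spins in the gaps, and average over lattice translations. Any limit point as $L\to\infty$ minimizes the specific free energy. It is therefore a translation invariant Gibbs state, by the variational principle for absolutely summable interactions \cite[Theorem 15.39]{Ge}.

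Fix a metric for the weak-$*$ topology. Since all the $\La_L$ are ordered, in this state the rescaled configuration is within distance $\kappa$ of the set $\{ms^+_\theta\}_\theta$ with probability at least $1-2\delta$. This holds for every small $\delta$ once $\gamma$ is small enough, so we may let $\delta\to0$ slowly as $\gamma\to0$. Every limiting law is then translation invariant and supported on $\{ms^+_\theta\}_\theta$, which forces $\theta$ to be uniform. This state and its rotation prove (i).

Finally, let $\mu$ be any translation invariant Gibbs state, and let $\eta>0$. Let $E$ be the event that, seen from at least a fraction $\eta$ of the sites, the configuration on $\La_L^\circ$ is at distance more than $\eta$ from $\{ms^\pm_\theta\}_{\pm,\theta}$. By the comparison above,
\[ \mu(E)\le e^{CNL+NF_+(\La_L)}\sum_\lambda Z_{\La_L}(\lambda)\,,\]
where the sum is over the labels compatible with $E$. For such labels, (\ref{stab}) gives $\cE(u)+\|u-\lambda\|_{L^1(\La_L)}\ge c(\eta)L^2$ if $n$ and $L$ are large. By (\ref{upper}) and (\ref{apriori}), $\mu(E)\to0$ as $L\to\infty$, for all large $n$. Together with translation invariance, this proves (ii).\qed

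\appendix

\section{The optimal periodic state and proof of Eq.~(\ref{stab})}\label{A}

Let $s$ be a pattern of stripes of width $h$. Solving $-\phi''+a^2\phi=s$, one finds that the mean of $s\phi$ is $a^{-2}\big(1-\frac2{ah}\tanh\frac{ah}2\big)$. This gives (\ref{es}), and
\be h^2e_{\rm s}'(h)=-\tau_\beta+\beta m^2\int\frac{\sinh ah-ah}{1+\cosh ah}\,\frac{\varpi(da)}{a^3}\,.\label{stat}\ee
The fraction $(\sinh ah-ah)/(1+\cosh ah)$ increases from $0$ to $1$. So under (\ref{cond}) there is a unique minimizer.

We now use the units of Section \ref{S2}, in which the optimal width is $h=1/\sqrt2$. The potential $v$ has the form (\ref{V}), with a measure $\varpi'$. Following \cite{R}, we write $v=v_0+v_1$, where
\[ \hat v_0(k)=\int\frac{\cosh ah-\cos h|k|}{1+\cosh ah}\,\frac{\varpi'(da)}{k^2+a^2}\,,\qquad
\hat v_1(k)=\int\frac{1+\cos h|k|}{1+\cosh ah}\,\frac{\varpi'(da)}{k^2+a^2}\,.\]
We have
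\[ \frac{\cosh ah-\cos h|k|}{k^2+a^2}=\int_0^h\cosh\big(a(h-r)\big)\frac{\sin r|k|}{|k|}\,dr\,,\]
and $\sin(r|k|)/|k|$ is the Fourier transform of $(2\pi)^{-1}(r^2-|x|^2)^{-1/2}1_{|x|<r}$. Hence $v_0$ is integrable, positive for $|x|<h$, and zero for $|x|>h$. The integral of $|x_1|$ against the last kernel is $r^2/2$, so the vanishing of (\ref{stat}) reads
\be \int|y_1|v_0(y)\,dy=\tau_\beta\,.\label{moment}\ee
The function $\hat v_1$ is bounded and nonnegative. It vanishes exactly where $h|k|$ is an odd multiple of $\pi$. In particular, $v_1*s=0$ for the optimal patterns.

Let $n_y(x)$ be the number of jumps of $u$ along the segment $[x,x+y]$. Let $d_y(x)\le n_y(x)$ be the indicator of $u(x)\ne u(x+y)$. By slicing \cite{AFP} and (\ref{moment}), each unit length of wall contributes $\tau_\beta$ to $\iint v_0(y)n_y(x)$. Also $u(x)u(x+y)=1-2d_y(x)$, and $n_y=d_y$ for an optimal pattern and $|y|<h$. Therefore, with $s=s_0^+$,
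\be \cE(u)=\int_{\rm walls}\big(\tau(\mathbf n)-\tau_\beta\big)+\iint v_0(y)\big(n_y(x)-d_y(x)\big)+\frac12\big\langle u-s,v_1*(u-s)\big\rangle\,.\ee
The last term is at least $c\|v_1*u\|_2^2$. Let $\mathcal D_u$ be the nonnegative measure in the variable $x$ defined by the first two terms and by $c|v_1*u|^2dx$. Its total mass is at most $\cE(u)$.

To prove (\ref{stab}), it suffices to show the following: if $\mathcal D_{u_i}\to0$ on bounded sets, then a subsequence of $u_i$ converges in $L^1_{\rm loc}$ to an optimal pattern. Indeed, each point counted by $\mathcal N_{R,\eta}$ then has a definite amount of $\mathcal D_u$ within a fixed distance.

Let $B_R$ be the disc of radius $R$. By slicing,
\be \Per(u_i;B_R)\le\mathcal D_{u_i}(B_{R+h})+\int_{B_{R+h}}dx\int dy\,v_0(y)\,d^{u_i}_y(x)\,.\label{per}\ee
So a subsequence converges to a profile $u$, and $v_1*u=0$. Since $n_y-d_y\ge2$ when $u(x)=u(x+y)\ne u(x+ty)$, this configuration of three points occurs for the limit only on a null set of $(x,y)$ with $|y|<h$, for each $t\in(0,1)$.

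It follows that in every open disc of diameter $h$ the density points of $\{u=1\}$ form a convex set, and so do those of $\{u=-1\}$. Hence the disc contains no wall or a single chord. The walls of $u$ are thus complete parallel lines, at mutual distances at least $h$.

By $v_1*u=0$ and Wiener's theorem, the spectrum of $u$, as a function of the normal coordinate, consists of odd multiples of $\pi/h$. As $u$ is bounded, it changes sign under a normal shift by $h$. So $u$ consists of stripes of width exactly $h$, with some normal $\mathbf n$.

Finally, pass to the limit in (\ref{per}), using the lower semicontinuity of $\Per$. This gives $\tau(\mathbf n)|B_R|/h\le\tau_\beta|B_R|/h+O(R)$. Hence $\tau(\mathbf n)=\tau_\beta$, so $\mathbf n$ is a lattice axis and $u$ is an optimal pattern.

\section{Proof of Eqs.~(\ref{seam})--(\ref{fill})}\label{B}

Write the double integral in $D_{A,A'}$ as $\int dy\,v(y)\int f(x)f(x+y)\,dx$, where $x\in A$ and $x+y\in A'$. The segment $[x,x+y]$ crosses a unit edge of $\partial A$. The points $x$ for which it crosses a given edge form a parallelogram of area at most $|y|$. So the range $|y|>\rho$ contributes at most
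\[ C|\partial A|\int_{|y|>\rho}|y|v(y)\,dy\le\kappa|\partial A|\,.\]
For $|y|\le\rho$, each rough edge contributes at most $C$. A smooth edge contributes its whole parallelogram, for all $y$ pointing into $A'$. There we may replace $f$ by an optimal pattern $s$, with an error $C/\rho$. The mean of $s(x)s(x+y)$ over any horizontal or vertical unit segment is $C_s(y)$. So the smooth edge contributes $2b+O(1/\rho)$, which proves (\ref{seam}).

The potential $V$ is radially decreasing and continuous away from $0$. By dominated convergence, the exact kernel differs from $v(x-y)$ by at most $\zeta_N(x-y)$, where $\int(1+|y|)\zeta_N\to0$. Moreover, if $v'\in L^1$ is fixed and $f'$ is bounded with zero average on each box, then $\|v'*f'\|_\infty=o(1)$. This gives the first formula in (\ref{disc}). For the second, cut off $v$ at a large fixed radius as above. The remaining integral involves only a neighborhood of $\partial A$, whose area is $O(|\partial A|)$.

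To prove (\ref{fill}), let $s'=\sign\sin\pi(k\cdot x-\theta)$, with $|k_1|=1$ or $|k_2|=1$. Its energy density consists of the wall energy and $\frac12s'(v*s')$. This density is invariant along the stripes and has period $1$ along a coordinate axis. Hence its integral over each cell equals its mean $e(k)$. For any finite union $A$ of cells, it follows that
\be \Per(s';A)+K_A(s')=\big(e(k)-e_*\big)|A|-\tfrac12D_{A,A^c}(s')\,.\label{exact}\ee
The function $e(k)$ is differentiable, because $\tau$ is, and it attains its minimum $e_*$ at $k=(1,\pm1)$.

In $R_S$ the filling is such a pattern, with $|k-(1,\pm1)|\le2/\ell$. Hence $(e(k)-e_*)|R_S|\le\kappa w$. Near each unit edge this pattern is within $C\rho^3/\ell=C/\rho^2$ of an optimal one. The same is true of the filling itself near the top of $R_S$, away from the corners. So, by (\ref{seam}), both $D_{R_S,R_S^c}(s')$ and the term $D$ produced by removing $R_S$ from $G$ are at most $\kappa w+C\ell$ in absolute value. The jumps of $u$ on the short sides of $R_S$ cost $C\ell\le\kappa w$.

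For the rest of $G$, use (\ref{exact}) with $s'=s_0^\pm$. There are at most $C\ell$ rough edges per side of $G$. Adding up these bounds gives (\ref{fill}).

\section{Proof of Eq.~(\ref{upper})}\label{C}

\emph{Typical boxes.} Let $r=n^{3/2}/N$, that is, $n^{3/2}$ lattice spacings. Suppose that $3q$ contains no dual-open path of diameter $r$. By duality it then contains a connected mesh of open paths, of spacing $O(r)$. So $q$ is sound and has an arm. Moreover, for a suitable absolute constant $C_0$, every site of $q$ connected to distance $C_0r$ is connected to the arms within $3q$.

We call $q$ \emph{typical} if, in addition, two conditions hold. The fraction of its sites connected to distance $C_0r$ is within $(\log n)^{-2}$ of $m$. The spins that the marks assign to its other sites contribute at most $(\log n)^{-2}$, in absolute value, to the average over $q$. For every admissible $\sigma$, the label of a typical box at distance at least $4g$ from the boundary is the spin of its arms.

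The two conditions concern averages of bounded functions of $z$ of range $O(r)$, whose means are $m+O(e^{-cn^{3/2}})$ and $0$. Split the sites of $q$ into $O(n^3)$ sublattices whose spacing is a large multiple of $r$. Each has at least $cn^3$ sites in $q$. By (\ref{mix}), the law of the corresponding variables is bounded by twice a product law, so Hoeffding's inequality applies. Together with the exponential decay of dual connections, this gives
\be \PP(q\text{ is not sound})\le e^{-cn^3}\,,\qquad\PP(q\text{ is not typical})\le e^{-cn^{3/2}}\,.\label{typ}\ee

\medskip
\noindent\emph{Large deviations.} Say that $\lambda$ \emph{occurs} if it is the label function of some admissible configuration. We claim that, for fixed $A_0>0$ and for all $U$ and $\lambda$, there is a profile $u_0$ on $U$ such that
\be -\frac1N\log\PP(\lambda\text{ occurs})\ge\Per(u_0;U)+A_0\|u_0-\lambda\|_{L^1(U)}-o(1)|U|\,.\label{LD}\ee

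First let $U$ be fixed, and suppose that (\ref{LD}) fails along a sequence $\lambda_n$. Testing with $u_0=1$ shows that $\PP(\lambda_n\text{ occurs})\ge e^{-C_1N}$ for some $C_1$. Apply (\ref{typ}) and (\ref{mix}) to families of well separated boxes. The probability of at least $Rn^2$ unsound boxes is at most $e^{-cRN}$. The probability of at least $n^{15/4}$ atypical boxes is at most $e^{-cn^{21/4}}$. So for large fixed $R$, the labels $\lambda_n$ occur for some $z$ outside both events.

For this $z$, assign to each sound box away from $\partial U$ the spin of one of its circuits, and to the other boxes the value $1$. Circuits of adjacent sound boxes intersect, so this profile has bounded perimeter. It differs from $\lambda_n$ by $o(1)$ in $L^1$. Hence a subsequence of $\lambda_n$ converges in $L^1(U)$ to a profile $u_0$.

Let $\eta>0$. By the structure of sets of finite perimeter and the Vitali--Besicovitch theorem \cite{AFP}, there are finitely many disjoint closed squares in the interior of $U$ with the following properties. The $i$-th square has side $l_i$, is centered on a wall of $u_0$, and is aligned with its normal $\mathbf n_i$. In this square $u_0$ differs from the corresponding half-plane profile on an area at most $\eta^2l_i^2$. Finally, $|\sum_il_i\tau(\mathbf n_i)-\Per(u_0;U)|\le\eta$.

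For large $n$, by averaging, the $i$-th square contains two segments of length $l_i$, orthogonal to $\mathbf n_i$ and on opposite sides of the center, at distances from it between $\eta l_i$ and $2\eta l_i$, with the following property. All the boxes meeting one segment have label $+1$ and all those meeting the other have label $-1$, with at most $C\eta l_i/g$ exceptions.

Suppose that $\lambda_n$ occurs, and close the edges meeting $\partial(2q)$ for each exceptional box $q$. Then no open path joins the two segments, because it would contain arms of both signs. So a dual path crosses the rectangle between them the long way. By finite energy, this event has probability at most $CN^2e^{-Nl_i(\tau(\mathbf n_i)-C\eta)}$. By (\ref{mix}), the bounds for different $i$ multiply. Letting $\eta\to0$, we obtain (\ref{LD}) along the subsequence, a contradiction.

For general $U$, cut $U$ along a grid of mesh $Rw$, shifted by a vector in $w\Z^2$ so that its length inside $U$ is at most $C|U|/Rw$. The pieces have finitely many shapes. If $\lambda$ occurs in $U$, then its restrictions occur in the pieces, after being set to zero near their boundaries. By (\ref{mix}), the probabilities multiply, up to a factor $e^{o(1)|U|}$. Joining the profiles of the pieces adds at most $C|U|/Rw$ to the perimeter. Since $R$ is arbitrary, (\ref{LD}) follows.

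\medskip
\noindent\emph{Extension to the plane.} Call a side $S$ of $U$ good if it is not penalized in $H_U$. This depends only on $\lambda$. For a good side, let $B$ be its block, let $s_S$ be a pattern of the required orientation with $\|\lambda-s_S\|_{L^1(B)}\le\eps$, and put $\Delta_S=\|u_0-\lambda\|_{L^1(B)}$.

By Fubini's theorem, there is a translate of $S'$ into $B$, at depth less than $\sqrt\eps$, on which the trace of $u_0$ is within $(\eps+\Delta_S)/\sqrt\eps$ of $s_S$ in $L^1$. Replace $u_0$ by $s_S$ between $S'$ and this translate.

Choose a square region $\hat U\supset U$, with $\operatorname{dist}(U,\partial\hat U)\ge3w$ and $|\partial\hat U|\le C\diam U$. On $G=\hat U\setminus U$ take the filling with the phases of the $s_S$, with orientation $-$ on $U_-$ and $+$ elsewhere. Outside $\hat U$ take $s_0^+$. This defines $u$. By (\ref{exact}) and (\ref{seam}),
\[ \cE(u)\le\Per(u;\hat U)+K_U(u)+K_G(u)+D_{U,G}(u)+\kappa|\partial\hat U|\,.\]

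The terms $\Per(u;G)+K_G(u)$ are bounded by (\ref{fill}), applied to the two parts of $G$, and by (\ref{seam}). For every $\sigma$ with labels $\lambda$, (\ref{disc}) gives
\[ K_U(u)\le K_U(\sigma)+C\|u-\lambda\|_{L^1(U)}+o(1)|U|\,,\]
and $\|u-\lambda\|_{L^1(U)}\le\|u_0-\lambda\|_{L^1(U)}+\kappa|\partial U|$.

A good side creates new walls of length at most $C(\ell+\Delta_S/\sqrt\eps)$. If $\Delta_S\le\eps$, it has at most $C\ell$ rough edges. Otherwise it has at most $w\le w\Delta_S/\eps$ of them. Any other side costs at most $Cw$, which is covered by its penalty if $M$ is large enough. With $A_0=Cw/\eps$ we conclude that
\begin{align*}
\cE(u)+\|u-\lambda\|_{L^1(U)}\le{}&\Per(u_0;U)+A_0\|u_0-\lambda\|_{L^1(U)}+H_U(\sigma)\\
&+\kappa\big(|\partial U|+\diam U\big)+o(1)|U|\,.
\end{align*}
Together with (\ref{LD}), this is (\ref{upper}).

\section{Proof of Eq.~(\ref{glue})}\label{D}

We keep the configuration in $\La$, except for a thin layer along $\Sigma=\partial\La\cap\partial G$, and force the configuration in $G$ to follow a filling.

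\medskip
\noindent\emph{The part that is kept.} Given $z$, let $\sigma^*$ be a maximizer for $\La$, with labels $\lambda$. Call the sides in $\Sigma$ \emph{good} or \emph{bad} according to whether or not they are $+$good. For each good side $S$, choose $\theta_S\in n^{-1}\Z$ such that $s_S=s^+_{\theta_S}$ is within $2\eps$ of $\lambda$ in $L^1$ of the block of $S$.

Consider the rows of boxes of $\La$ that are parallel to $S'$ and lie over it. A box is \emph{wrong} if its label differs from $s_S$, or if it is within $10g$ of a wall of $s_S$ or of an end of its row. Otherwise it is \emph{right}. By averaging, there are three consecutive rows, at depth between $10g$ and $\sqrt\eps$, that contain at most $C\sqrt\eps/g$ wrong boxes. The \emph{slab} of $S$ is the rectangle between $S'$ and the first of these rows.

Let $d$ denote the list of the good sides, with their phases, their three rows and the wrong boxes in these rows. It takes at most $e^{o(1)N|\Sigma|}$ values. Fix $d$, and put
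\[ \Delta=\ell\,\#\{\text{good sides}\}+w\,\#\{\text{bad sides}\}\,.\]
Let $\cK$ be the graph of the sites of $\La^\circ$ outside the interiors of the slabs. Let $\xi$ consist of the edge states and the marks in $\cK$. Let $\Phi_d(\xi)$ be the largest value of $e^{-NH^+_\La(\sigma^*)}$ over the $z$ compatible with $\xi$ and $d$, or zero if there are none. Then
\be e^{-NF_+(\La)}\le\sum_d\EE\,\Phi_d(\xi)\,.\label{sumd}\ee
For each $\xi$ with $\Phi_d(\xi)>0$, we fix a configuration $\sigma^*$ attaining this value. From now on $z$ is a new sample of $\PP$, conditioned on $\xi$.

The sites of $\La'^\circ\setminus\cK$ are called \emph{new}. The edges joining them to $\cK$ form the \emph{frontier}. A frontier edge is \emph{safe} if its endpoint in $\cK$ lies in a right box of a first row. At most $CN\Delta$ frontier edges are not safe.

\medskip
\noindent\emph{Creating the walls.} Let $u$ be the filling of $G$ with orientation $+$ and phases $\theta_S$. Extend it by $s_S$ to the rectangle of depth $1$ in $\La$ over each good $S'$, and by $s_0^+$ to the rest of the plane.

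From the walls of $u$ in $G$, remove the parts within $10g$ of the boundaries of the blocks and of the rectangles $R_S$. This leaves $O(|G|)$ segments of length at most $2w$. Along each segment, the domain wall of the restriction of $u$ to the lattice is a dual path. Let $\cW$ be the event that:
\begin{itemize}
\item the endpoints of each of these paths are joined by a dual-open path within distance $g$ of the segment;
\item all the other edges between new sites across which $u$ changes sign are closed;
\item all the frontier edges that are not safe are closed.
\end{itemize}

For a segment of length $l$ and normal $\mathbf n$, the first condition has probability at least $e^{-N(l\tau(\mathbf n)+o(1))}$. To see this, divide the segment into steps of a large fixed number of lattice spacings. Approximate the connection across each step by a connection within a fixed finite box, and use the FKG inequality. By (\ref{mix}), the same bound holds given $\xi$. All three conditions are decreasing in $\omega$. The FKG inequality and finite energy therefore give
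\be \PP(\cW\,|\,\xi)\ge\exp\Big\{-N\big[\Per(u;G)+C\Delta+o(1)|G|\big]\Big\}\,.\label{W}\ee

Call a box of $G$ \emph{far} if its distance from $\partial G$ and from the walls of $u$ is at least $20g$. The other boxes of $G$ have total area $o(1)|G|$. By (\ref{mix}) and (\ref{typ}), a far box is atypical with probability $o(1)$, given $\xi$ and $\cW$. By Markov's inequality, with conditional probability at least $1/2$, the atypical far boxes have total area $o(1)|G|$. Let $\cW'\subset\cW$ be this event.

\medskip
\noindent\emph{Choosing the spins.} On $\cW$, each dual-open path above and the lattice domain wall with the same endpoints form a cycle modulo $2$. Flip $u$ inside these cycles. We obtain a function $\chi$ on the new sites that is constant along open edges, and that equals $u$ at distance more than $g$ from the segments.

Extend $\chi$ to $\cK$ as follows. On a cluster of $\cK$ that meets a right box $q$ of a first row, let $\chi$ be the value of $s_S$ on $q$. On the other clusters let $\chi=\sigma^*$. A cluster that meets $q$ and leaves $2q$ contains an arm, so $\sigma^*$ already has that value on it. Right boxes with different values are at distance at least $10g$. Hence $\chi$ is well defined, and $\chi=\sigma^*$ on $\cK$ at distance more than $5g$ from the frontier. The values of $\chi$ agree across safe edges, so $\chi$ is constant on the clusters of $\La'^\circ$.

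Call a cluster of $\La'^\circ$ \emph{special} if it contains one of the following: an endpoint of a frontier edge that is not safe; a site on the boundary of a wrong box of the three rows; or an arm of a sound box that is far or belongs to a third row. The special clusters are determined by $\omega$ and $d$. Their number is at most
\[ n_0=CN\Delta+o(1)N|G|\,.\]

Every cluster of $\cK$ that touches the frontier and reaches distance $5g$ from it is contained in a special cluster. Indeed, if it starts from a safe edge, it leaves the three rows either through an end or through the third row. It then meets a wrong box, or it contains an arm of a right box of the third row. Such a box is still sound, because its soundness depends only on $\xi$.

Reset the mark of the first site of each special cluster to the value of $\chi$. Let $\sigma'$ be the admissible configuration for the new marks that equals $\chi$ on the boundary clusters of $\La'^\circ$. A cluster of $\cK$ that does not touch the frontier is a cluster of both $\La^\circ$ and $\La'^\circ$, and it keeps its spin. Therefore $\sigma'=\sigma^*$ on $\cK$ at distance more than $5g$ from the frontier. The new marks do not affect the small clusters of the far boxes. So each typical far box stays typical, and its label is the value of $u$.

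\medskip
\noindent\emph{The energy.} On $\cW'$, write $K_{\La'}=K_\La+K_G+D_{G,\La}$. In $\La$, the configurations $\sigma'$ and $\sigma^*$ differ on an area at most $C\sqrt\eps\,|\Sigma|$, so
\[ K_\La(\sigma')\le K_\La(\sigma^*)+\kappa|\Sigma|\,.\]
By (\ref{disc}) and (\ref{fill}),
\[ \Per(u;G)+K_G(\sigma')\le\kappa|\partial G|+o(1)|G|\,.\]

In the $\rho$-neighborhood of a unit edge of a good $S'$, away from its ends, the box averages of $\sigma'/m$ are close to $s_S$. The $L^1$ error is at most $C(\rho\sqrt\eps+\rho^{-2})+o(1)$, plus $C$ times the area of the atypical far boxes there. Hence there are at most $C\Delta+o(1)|G|$ rough edges, and (\ref{seam}) bounds $D_{G,\La}$.

The penalties of the bad sides are absent from $H^+_{\La'}$. The blocks of $\La$ that do not touch $\Sigma$ keep their labels. The blocks of $G$ that do not touch $\Sigma$ have $u=s_0^+$, so all but $o(1)|G|$ of them are $+$good. The remaining boundary blocks of $\La'$ cost at most $Cwj$. Altogether,
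\be\begin{split}
H^+_{\La'}(\sigma')+\Per(u;G)\le{}&H^+_\La(\sigma^*)-Mw\,\#\{\text{bad sides}\}+C\Delta\\
&+\kappa|\partial G|+Cwj+o(1)|G|\,.
\end{split}\label{en}\ee

The marks are uniform and independent of $\omega$. For fixed $\omega$ and $d$, the resetting of the marks is at most $2^{n_0}$ to one. Hence
\[ e^{-NF_+(\La')}\ge2^{-n_0}\,\EE\big[1_{\Phi_d(\xi)>0}\,1_{\cW'}\,e^{-NH^+_{\La'}(\sigma')}\big]\,.\]
Insert (\ref{W}) and (\ref{en}). The terms $\Per(u;G)$ cancel. The constants multiplying $\Delta$ do not depend on $M$, so for large $M$ the penalties pay for the bad sides. The good sides contribute $C\ell|\Sigma|/w\le\kappa|\partial G|$. We arrive at
\[ e^{-NF_+(\La')}\ge\EE\,\Phi_d(\xi)\,\exp\Big\{-N\big[\kappa|\partial G|+Cwj+o(1)|G|\big]\Big\}\,.\]
Summing over $d$ and using (\ref{sumd}) proves (\ref{glue}).

\end{document}
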